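\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{booktabs,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist{leftmargin=*,itemsep=2pt,topsep=3pt}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Sym}{\mathbb S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Nr}{N_\epsilon^{\mathrm{rand}}}
\newcommand{\Nd}{N_\epsilon^{\mathrm{det}}}
\newcommand{\Nq}{N_\epsilon^{\mathrm{quad}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
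\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{\textbf{Optimal Accuracy Dependence in Exact-Value Zeroth-Order\\
Smooth Strongly Convex Optimization}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the number $N_\epsilon$ of exact function values needed to
minimize, to error $\epsilon$, a $\beta$-smooth and $\mu$-strongly convex
function on $\R^d$ whose minimizer has norm at most $R/2$. Write
$\kappa=\beta/\mu$, $Q=\beta R^2/\epsilon$, and
$M_\epsilon=\min\{\sqrt Q,\sqrt\kappa[1+\log_+(Q/\kappa)]\}$.
For $\kappa\ge2$ and for $d,Q$ above universal thresholds,
\[
\begin{aligned}
N_\epsilon&\ge c\,d\min\{M_\epsilon,\ d(1+\log Q/\log d)\},\\
N_\epsilon&\le C\,d\min\{M_\epsilon,\ d\log Q\}.
\end{aligned}
\]
The new result is the lower bound. It holds for randomized algorithms with
unrestricted queries and uses $C^\infty$ objectives. It shows that
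$N_\epsilon=\Theta(dM_\epsilon)$ at every accuracy whenever
$\kappa\le(d/\log d)^2$, so all three factors in the rate
$d\sqrt\kappa\log(\mu R^2/\epsilon)$ are necessary together. For larger
$\kappa$, a gap of at most $O(\log d)$ remains. On quadratics the complexity
is $\Theta(d\min\{M_\epsilon,d\})$ for every $\kappa\ge2$. The proof combines
a volume argument on the positive semidefinite cone with a smooth nesting of
independent random quadratics.
\end{abstract}

\noindent\textbf{AI Usage.} This manuscript was produced by an AI system. Its
proofs have not been formally verified.

\section{Introduction}
An exact-value method sees its objective only through the real numbers $f(x)$
at points of its choice. We ask how many such numbers it needs to find
$\widehat x$ with
\[
f(\widehat x)-f^\star\le\epsilon,
\]
when $f:\R^d\to\R$ is $\beta$-smooth and $\mu$-strongly convex and its
minimizer has norm at most $R/2$. Besides $d$, the answer depends on
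\[
\kappa=\frac\beta\mu,\qquad Q=\frac{\beta R^2}{\epsilon}.
\]
Accelerated methods need $O(M_\epsilon)$ gradients, where
\begin{equation}\label{eq:M}
M_\epsilon:=\min\bigl\{\sqrt Q,\ \sqrt\kappa\,[1+\log_+(Q/\kappa)]\bigr\},
\end{equation}
and $d+1$ values approximate one gradient as well as desired. The resulting
cost is $O(dM_\epsilon)$. At high accuracy this is the product
$d\cdot\sqrt\kappa\cdot\log(\mu R^2/\epsilon)$.

\paragraph{The high-accuracy frontier.}
Wu et al.\ \cite{wu} proved the lower bound
$\Omega(d\min\{\sqrt Q,\sqrt\kappa,(d/\log d)^{1/3}\})$ for deterministic
algorithms with bounded queries, and left the accuracy logarithm open. Dorn et
al.\ \cite{dorn} raised the third term to $d$ and allowed randomization and
arbitrary queries. With a second family of functions, they also obtained the
logarithm for constant condition numbers. For $\kappa\ge2$ their two results
combine to
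\begin{equation}\label{eq:known}
\Omega\bigl(d\min\{\sqrt Q,\sqrt\kappa,d\}+d\log Q\bigr).
\end{equation}
Here conditioning and accuracy contribute additively, and \cite{dorn} records
the joint rate for growing $\kappa$ as open. Quadratics alone cannot settle
it, since $O(d^2)$ values identify a quadratic completely.

\paragraph{Our answer.}
The two contributions multiply. For $\kappa\ge2$ and large $d$ and $Q$, both
the randomized and the deterministic complexity satisfy
\begin{equation}\label{eq:main}
\boxed{\;
c\,d\min\Bigl\{M_\epsilon,\ d\Bigl(1+\frac{\log Q}{\log d}\Bigr)\Bigr\}
\le N_\epsilon\le
C\,d\min\{M_\epsilon,\ d\log Q\}.\;}
\end{equation}
In particular, if $2\le\kappa\le(d/\log d)^2$, then for every
$\epsilon\le\mu R^2/800$,
\[
N_\epsilon=\Theta\Bigl(d\sqrt\kappa\,\log\frac{\mu R^2}{\epsilon}\Bigr).
\]

\paragraph{Why the product matters.}
The bound \eqref{eq:known} is compatible with a method that pays for poor
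conditioning once and then gains each further digit with $O(d)$ values, for
example by learning a preconditioner. The bound \eqref{eq:main} rules out such
a method. The difference can be polynomial. For $\kappa=d$ and
$\epsilon=e^{-d}\mu R^2$, the bound of \cite{wu} is about $d^{4/3}$, the bound
\eqref{eq:known} is of order $d^2$, and the true complexity is
$\Theta(d^{5/2})$.

\subsection{Contributions}
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item \textbf{A product lower bound at every accuracy.}
Theorem~\ref{thm:lower} gives the left side of \eqref{eq:main}. It is tight up
to constants for $\kappa\le(d/\log d)^2$, and within $O(\log d)$ for all
$\kappa\ge2$.
\item \textbf{The complexity of strongly convex quadratics.}
Theorem~\ref{thm:quad} gives the rate $\Theta(d\min\{M_\epsilon,d\})$ with no
upper restriction on $\kappa$.
\item \textbf{A lower bound for general linear measurements.}
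Theorem~\ref{thm:block} shows that order $d^2$ adaptive measurements of a
Hessian with condition number $k$ are needed to reach error
$\exp(-C(1+d/\sqrt k))$, even with very small success probability.
\item \textbf{Superquadratic growth for Lipschitz objectives.}
Corollary~\ref{cor:lip} gives $\Omega(d^2\log(1/\epsilon)/\log d)$ at high
accuracy, within $O(\log^2d)$ of Protasov's method.
\end{enumerate}

\subsection{Technical overview}
A value of a quadratic with a known linear term is one linear measurement of
its Hessian $A$. After $d^2/5$ measurements, the consistent matrices form an
affine space, called a fiber, whose dimension is still of order $d^2$. Suppose
that the algorithm has found $x$ with $\norm{Ax-b}\le\rho$ and has also
measured $Ax$. Then this residual bound holds on the entire fiber. Every unit
null vector of every singular matrix in the fiber is therefore almost
orthogonal to $b$.

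Singular matrices cannot be avoided. A convex body of high dimension has most
of its volume near its boundary, and the boundary of the positive semidefinite
cone consists of singular matrices. Under a rotation-invariant law, a null
vector is almost orthogonal to $b$ with probability only $O(\rho\sqrt d)$. We
repeat this argument on smaller and smaller faces of the cone and gain that
factor each time. The resulting probability is small enough to survive a change
of measure to well-conditioned matrices.

To pass the $d^2$ barrier, we replace the quadratic near its minimizer by a
small independent copy, and then iterate. Each copy costs order $d^2$ values,
and none affects an oracle answer until the preceding one has been solved.

\subsection{Scope and organization}
Only oracle calls are counted, and constants are not optimized. We assume
$\kappa\ge2$; the range $1\le\kappa\le2$ is settled in \cite{dorn}. We do not
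remove the factor $\log d$ that can separate the two sides of \eqref{eq:main}
when $\kappa>(d/\log d)^2$.

Section~\ref{sec:related} reviews earlier bounds, Section~\ref{sec:model}
states the results, and Section~\ref{sec:upper} treats the upper bounds.
Sections~\ref{sec:arch}--\ref{sec:nest} construct and analyze the hard
instances. Section~\ref{sec:calib} fits them to the given parameters, and
Section~\ref{sec:land} lists the resulting regimes.

\section{Related work and rate comparison}\label{sec:related}

\paragraph{Value-oracle algorithms.}
Accelerated gradient-free methods were analyzed by Nesterov and Spokoiny
\cite{ns}. We use the deterministic version of \cite{wu}. For general convex
functions, Protasov \cite{protasov} reaches relative error $\epsilon$ with
$O(d^2\log d\log(1/\epsilon))$ values. The term $d^2\log Q$ in \eqref{eq:main}
is a routine application of the center-of-gravity method \cite{levin,newman}.
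We claim no novelty for any of the upper bounds.

\paragraph{Exact-value lower bounds.}
Nearly quadratic bounds for Lipschitz objectives are due to Kerger
\cite{kerger} for deterministic algorithms and to Zhang et al.\ \cite{zhang}
for randomized ones. Smooth objectives are treated in \cite{wu,wu2,dorn}.

The closest work is \cite{dorn}, and two parts of our framework appear there.
The first is a Wishart Hessian studied on the affine slices that value queries
cut out. The second is a nested family of smooth perturbations, each invisible
outside a small ball. Nesting as a source of $\log(1/\epsilon)$ goes back to
Nemirovski and Yudin \cite{ny}. On each slice, \cite{dorn} compares the mean of
the inverse matrix with the inverse of the mean, which gives hardness at
constant relative accuracy. Each of its nested levels hides one direction and
costs order $d$ values. Our dilation argument gives hardness at exponentially
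small accuracy, and each of our levels hides a full matrix and costs order
$d^2$ values.

\paragraph{Matrix--vector lower bounds.}
Braverman et al.\ \cite{bhsw} used the smallest eigenvalue of a Wishart matrix
to prove lower bounds for gradient queries. Derezi\'nski, Epperly, and Meyer
\cite{dem} and Shamir \cite{shamir} proved that randomized algorithms need
$\Omega(\sqrt\kappa\log(1/\epsilon))$ matrix--vector products in sufficiently
large dimension. These results do not supply the extra factor $d$, because $d$
adaptive scalar queries can do more than evaluate one product.

\begin{table}[ht]
\centering\small
\caption{Exact-value bounds for $\kappa\ge2$, up to universal constants.}
\smallskip
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}llll@{}}
\toprule
Type & Bound & Algorithms & Reference\\
\midrule
Upper & $dM_\epsilon$ & deterministic, bounded queries & \cite{wu}\\
Lower & $d\min\{\sqrt Q,\sqrt\kappa,(d/\log d)^{1/3}\}$
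 & deterministic, bounded queries & \cite{wu}\\
Lower & $d\min\{\sqrt Q,\sqrt\kappa,d\}+d\log Q$
 & randomized, arbitrary queries & \cite{dorn}\\
Lower & $d\min\{M_\epsilon,\ d(1+\log Q/\log d)\}$
 & randomized, arbitrary queries & This work\\
\bottomrule
\end{tabular}
\end{table}

\section{Problem formulation and main results}\label{sec:model}

Norms are Euclidean for vectors and spectral for matrices. We write $B(z,r)$
for a closed ball and $\Sym^n$ for the real symmetric $n\times n$ matrices.
Logarithms are natural, and $\log_+=\max\{0,\log\}$. The letters $c,C$ denote
positive universal constants that may change from line to line.

\begin{definition}[Objective class]
The class $\cF_{\mu,\beta}(d,R)$ consists of the differentiable,
$\mu$-strongly convex functions on $\R^d$ with $\beta$-Lipschitz gradient and
minimizer in $B(0,R/2)$.
\end{definition}

A randomized $T$-call algorithm draws a seed independent of $f$. It chooses
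queries $x_1,\ldots,x_T\in\R^d$ and an output $\widehat x\in\R^d$. Each is an
everywhere defined Borel function of the seed and of the values returned so
far.

\begin{definition}[Minimax complexities]
Let $\Nr$ be the least $T$ for which some randomized $T$-call algorithm
satisfies $\Prob\{f(\widehat x)-f^\star\le\epsilon\}\ge2/3$ for every
$f\in\cF_{\mu,\beta}(d,R)$. Define $\Nq$ in the same way for the quadratic
functions in this class. Define $\Nd$ for the whole class and for deterministic
algorithms whose queries and output lie in $B(0,R)$.
\end{definition}

The last quantity is the one studied in \cite{wu}, and $\Nq\le\Nr\le\Nd$. Our
standing assumptions are
\begin{equation}\label{eq:assume}
d\ge600,\qquad \kappa\ge2,\qquad Q\ge1600.
\end{equation}

\begin{theorem}[Deterministic upper bound]\label{thm:upper}
Under \eqref{eq:assume}, $\Nd\le Cd\min\{M_\epsilon,d\log Q\}$.
\end{theorem}

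Both lower bounds come from the next theorem. A \emph{linear measurement} of
$H\in\Sym^d$ is a number $\tr(UH)$, with $U\in\Sym^d$ chosen by the algorithm.
Algorithms that use such measurements are defined as above.

\begin{theorem}[Hard random quadratic]\label{thm:block}
Let $d\ge600$ and $k\ge3/2$, and put
\[
\delta_k:=\exp\bigl(-10^5(1+d/\sqrt k)\bigr).
\]
There are a fixed vector $b\in\R^d$ and a law $\nu_k$ on
\[
\{H\in\Sym^d:\ I\preceq H\preceq kI,\ \ b^\top H^{-1}b\le6\}
\]
with the following property. Let $H\sim\nu_k$ and
$q_H(y):=\frac12y^\top Hy-\ip by$. The output $\widehat y$ of any randomized
algorithm making at most $d^2/16$ adaptive linear measurements of $H$ satisfies
\[
\Prob\{q_H(\widehat y)-q_H^\star\le\delta\}\le\delta^{1/4}
\qquad\text{for all }0<\delta\le\delta_k.
\]
\end{theorem}

\begin{theorem}[Product lower bound]\label{thm:lower}
Under \eqref{eq:assume},
\[
\Nr\ge c\,d\min\Bigl\{\sqrt Q,\ \sqrt\kappa\,[1+\log_+(Q/\kappa)],\
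d\Bigl(1+\frac{\log Q}{\log d}\Bigr)\Bigr\}.
\]
The bound remains true if the class is restricted to its $C^\infty$ members.
\end{theorem}

\begin{theorem}[Quadratic objectives]\label{thm:quad}
Under \eqref{eq:assume}, $\Nq=\Theta(d\min\{M_\epsilon,d\})$.
\end{theorem}

\begin{corollary}[Optimal region]\label{cor:opt}
Assume \eqref{eq:assume}. If $\kappa\le(d/\log d)^2$ or $M_\epsilon\le d$, then
$\Nr$ and $\Nd$ are both $\Theta(dM_\epsilon)$. In all cases the bounds of
Theorems~\ref{thm:upper} and~\ref{thm:lower} differ by a factor $O(\log d)$.
\end{corollary}

\begin{corollary}[Lipschitz convex objectives]\label{cor:lip}
Let $d\ge600$ and $0<\epsilon\le1/(2d^2)$. Minimizing convex $1$-Lipschitz
functions on $B(0,1)$ to error $\epsilon$ with probability $2/3$ requires at
least $c\,d^2\log(1/\epsilon)/\log d$ exact values.
\end{corollary}

\section{Proof of the upper bounds}\label{sec:upper}

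\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The bound $\Nd\le CdM_\epsilon$ holds for all $d\ge1$, $\kappa\ge1$, and
$Q\ge1$ by \cite[Theorem~3.4]{wu}.

For the second bound, start from $X_0=B(0,R/2)$ and let $y_i$ be the centroid
of $X_i$. Forward differences at $y_i$ with step
$h=\epsilon/(\beta R\sqrt d)\le R/2$ use $d+1$ values in $B(0,R)$. They give a
vector $v_i$ with
\[
\norm{v_i-\nabla f(y_i)}\le\frac{\beta h\sqrt d}2=\frac\epsilon{2R}.
\]
If $v_i=0$, then $y_i$ is $\epsilon$-optimal by convexity. Otherwise set
$X_{i+1}=\{x\in X_i:\ip{v_i}{x-y_i}\le0\}$. A cut through the centroid keeps at
most a fraction $1-1/e$ of the volume \cite{grunbaum}.

The set $x^\star+Q^{-1/2}(X_0-x^\star)\subseteq X_0$ has relative volume
$Q^{-d/2}$, and $f\le f^\star+\epsilon/2$ on it. Within $O(d\log Q)$ steps,
some point $x$ of this set is cut off, say at step $i$. Then
\[
f(y_i)\le f(x)-\ip{\nabla f(y_i)}{x-y_i}\le f(x)+\epsilon/2\le f^\star+\epsilon.
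\]
Returning the best centroid proves the bound.
\end{proof}

A quadratic is determined by its $(d+1)(d+2)/2$ values at $0$, $\pm Re_i/2$,
and $R(e_i+e_l)/2$ for $i<l$. Hence
\begin{equation}\label{eq:quad-upper}
\Nq\le Cd\min\{M_\epsilon,d\}.
\end{equation}

\section{Architecture of the lower bound}\label{sec:arch}

Let $W$ have density proportional to $e^{-\tr W}$ on the positive semidefinite
cone of $\Sym^d$. Its norm is of order $d$. Section~\ref{sec:dilation} bounds
the probability of certifying a residual $\rho$ for $W$ by
\[
\bigl(Ce^{Cm}\rho\sqrt d\bigr)^m,
\]
where $m\le cd$ is the number of eigenvalues removed in the argument.

The hard Hessian is a multiple of $W+(p^2/d)I$ with $p\asymp1+d/\sqrt k$. The
shift multiplies the density by at most $e^{p^2}$. With $m\asymp p$, a residual
satisfying $\rho\sqrt d\le e^{-Cp}$ absorbs this loss. This gives
Theorem~\ref{thm:block} in Section~\ref{sec:hardquad}.

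Sections~\ref{sec:smooth} and~\ref{sec:nest} join independent quadratics
smoothly. Passing from one Hessian to the next uses a range of radii polynomial
in $k$. One level therefore costs order $d^2$ values and lowers the logarithm
of the error by $O(d/\sqrt k+\log(2k))$. The ratio of these two quantities is
at least of order $d\sqrt k$ when $k\le(d/\log d)^2$.

\section{Dilation of measurement fibers}\label{sec:dilation}

Fix $d\ge600$ and set
\[
L:=9d,\qquad D:=d^2/4.
\]
In this section $j$ is an integer with $0\le j\le d/300$, and $n=d-j$.
Integrals over $\Sym^n$ use the measure $dA=\prod_{i\le l}dA_{il}$.

\subsection{Fibers and solved sets}

A \emph{policy of depth $T$} on $\Sym^n$ makes $T$ deterministic linear
measurements, each chosen as a function of the earlier answers. Its
\emph{fibers} are the nonempty sets of matrices that share a transcript. Each
fiber is an affine subspace of codimension at most $T$.

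\begin{lemma}[Fiberwise comparison]\label{lem:fubini}
Let $\varphi,\psi\ge0$ be Borel functions on $\Sym^n$. Suppose that
$\int_E\varphi\le\int_E\psi$ for every fiber $E$ of a policy, with respect to
Lebesgue measure on $E$. Then $\int_{\Sym^n}\varphi\le\int_{\Sym^n}\psi$.
\end{lemma}

\begin{proof}
We prove the statement with any affine subspace in place of $\Sym^n$, by
induction on the depth. Depth zero is trivial. The first measurement is a fixed
linear functional. If it is constant on the subspace, discard it. Otherwise its
level sets are parallel hyperplanes, and on each of them the remaining
measurements form a policy of smaller depth. The inequality holds on each
hyperplane by induction, and Tonelli's theorem completes the step.
\end{proof}

\begin{definition}[Solved set]\label{def:solved}
Let $0<\rho<1$. A Borel set $S\subseteq\Sym^n$ is \emph{$\rho$-solved} if
\begin{enumerate}[label=(\roman*)]
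\item $S$ is a union of fibers of a policy of depth at most $d^2/5$ whose first
measurement is the trace;
\item there are a unit vector $v$ and a number $\xi<\infty$ such that each
$A\in S$ admits an $x$ with $\norm x\le\xi$ and $\norm{Ax-v}\le\rho$.
\end{enumerate}
\end{definition}

The fibers in (i) have dimension at least $n^2/2-d^2/5\ge D$.

\subsection{Weighted Wishart masses}

Define
\[
Z_j:=\int_{\{A\in\Sym^{d-j}:A\succeq0\}}(\det A)^je^{-\tr A}\,dA,
\qquad
g(t):=\int_0^t\min\Bigl\{\sqrt{\frac{2d}s},\frac{2d}s\Bigr\}\,ds.
\]
Thus $g(t)=2\sqrt{2dt}$ for $t\le2d$, and $g(t)\to\infty$ as $t\to\infty$. For
a unit vector $u\in\R^n$, let $V_u$ be an $n\times(n-1)$ matrix whose columns
form an orthonormal basis of $u^\perp$. The following facts are proved in
Appendix~\ref{app:wishart}.

\begin{lemma}[Wishart estimates]\label{lem:wishart}
Let $u$ be uniform on the unit sphere of $\R^n$, and let $t>0$.
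\begin{enumerate}[label=(\roman*)]
\item There is $\omega_n>0$ such that, for every Borel $\varphi\ge0$,
\[
\int_{A\succeq0}\varphi(A)\,dA
=\omega_n\int_0^\infty\E_u\int_{\{A'\in\Sym^{n-1}:A'\succeq0\}}
\varphi(\sigma I+V_uA'V_u^\top)\det A'\,dA'\,d\sigma.
\]
\item $\omega_nt^jZ_{j+1}/Z_j\le d\,e^{g(t)}$.
\item If $A\succeq0$ has density proportional to $\det(A+tI)^je^{-\tr A}$, then
$\E\tr(A+tI)^{-1}\le\sqrt{2d/t}$. Moreover,
$\int_{A\succeq0}\det(A+tI)^je^{-\tr A}\,dA\le Z_je^{jg(t)}$.
\item $\Prob\{|\ip uv|\le\rho\}\le\rho\sqrt d$ for every unit vector $v$ and
every $\rho>0$.
\end{enumerate}
\end{lemma}

Let $\cK_t:=\{A\in\Sym^n:0\preceq A\preceq(L+t)I\}$. For a Borel set
$S\subseteq\Sym^n$, put
\[
J_j(S,t):=\frac1{Z_j}\int_{S\cap\cK_t}\det(A+tI)^je^{-\tr A}\,dA.
\]
Let $J_j^{<h}(S,t)$ be the part of this integral on which
$\lambda_{\min}(A)<h$. By dominated convergence, $J_j(S,t)$ is continuous in
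$t$. By Lemma~\ref{lem:wishart}(iii),
\begin{equation}\label{eq:trivial}
J_j(S,t)\le e^{jg(t)}.
\end{equation}

\subsection{Removing one eigenvalue}

The first lemma says that $J_j(S,t)$ grows quickly with $t$ unless $S$ has mass
near the singular matrices. The second bounds that mass in terms of solved sets
of one lower dimension.

\begin{lemma}[Dilation]\label{lem:dilate}
If $S\subseteq\Sym^n$ is $\rho$-solved and $t,h>0$, then
\[
J_j(S,t)-J_j^{<h}(S,t)\le\Bigl(1+\frac h{L+t}\Bigr)^{-D}J_j(S,t+h).
\]
\end{lemma}

\begin{proof}
Put $\alpha=h/(L+t)$. By Lemma~\ref{lem:fubini}, it suffices to compare the two
integrals on one fiber $E\subseteq S$ that meets $\cK_t$. Choose
$A_0\in E\cap\cK_t$ and define
\[
\Psi(A):=A+\alpha(A-A_0).
\]
This is a bijection of $E$ with Jacobian
$(1+\alpha)^{\dim E}\ge(1+\alpha)^D$. It preserves the trace, which is constant
on $E$.

Let $A\in E\cap\cK_t$ satisfy $A\succeq hI$. Since
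$0\preceq\alpha A_0\preceq hI$,
\[
0\preceq A-hI\preceq\Psi(A)\preceq(1+\alpha)A\preceq(L+t+h)I.
\]
Hence $\Psi(A)\in\cK_{t+h}$ and $\det(\Psi(A)+(t+h)I)\ge\det(A+tI)$. The change
of variables $A\mapsto\Psi(A)$ gives the inequality on $E$.
\end{proof}

\begin{lemma}[Deflation]\label{lem:deflate}
Let $j+1\le d/300$, and let $S\subseteq\Sym^n$ be $\rho$-solved with bound
$\xi$. Let $t,h>0$, and suppose that $\rho':=\rho+h\xi<1$. Then
\[
J_j^{<h}(S,t)\le h\,d\,e^{g(t+h)}\,\rho'\sqrt d\ \sup_{S'}J_{j+1}(S',t+h),
\]
where $S'$ ranges over the $\rho'$-solved subsets of $\Sym^{n-1}$.
\end{lemma}

\begin{proof}
For $0\le\sigma<h$ and a unit vector $u$, let
\[
S_{\sigma,u}:=\{A'\in\Sym^{n-1}:\sigma I+V_uA'V_u^\top\in S\}.
\]
Write $A=\sigma I+V_uA'V_u^\top$. Then
$\tr(UA)=\sigma\tr U+\tr(V_u^\top UV_uA')$. The policy for $S$ therefore
induces a policy on $\Sym^{n-1}$ of the same depth, again beginning with the
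trace. The set $S_{\sigma,u}$ is a union of its fibers.

Let $A'\in S_{\sigma,u}$, and take $v$ and $x$ for $A$ as in
Definition~\ref{def:solved}. Then
\[
\norm{A'V_u^\top x-V_u^\top v}^2+\ip uv^2
=\norm{(A-\sigma I)x-v}^2\le\rho'^2.
\]
So $S_{\sigma,u}$ is empty unless $|\ip uv|\le\rho'$. In that case
$V_u^\top v\ne0$, and
\[
\norm{A'V_u^\top x-V_u^\top v}^2\le\rho'^2(1-\ip uv^2)
=\rho'^2\norm{V_u^\top v}^2.
\]
Dividing $V_u^\top x$ and $V_u^\top v$ by $\norm{V_u^\top v}$ shows that
$S_{\sigma,u}$ is $\rho'$-solved.

Now apply Lemma~\ref{lem:wishart}(i), in which $\sigma=\lambda_{\min}(A)$. For
$A'\succeq0$, the condition $A\in\cK_t$ implies $A'\preceq(L+t+h)I$. Also,
\[
\det(A+tI)^j\det(A')\,e^{-\tr A}
\le(t+h)^j\det(A'+(t+h)I)^{j+1}e^{-\tr A'}.
\]
Consequently,
\[
J_j^{<h}(S,t)\le\frac{\omega_n(t+h)^jZ_{j+1}}{Z_j}
\int_0^h\E_u\,J_{j+1}(S_{\sigma,u},t+h)\,d\sigma.
\]
Parts (ii) and (iv) of Lemma~\ref{lem:wishart} finish the proof.
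\end{proof}

\subsection{Solved sets have small probability}

\begin{proposition}[Probability of a solved set]\label{prop:small}
Let $W\in\Sym^d$ have density $Z_0^{-1}e^{-\tr W}$ on $\{W\succeq0\}$. For
every $\rho$-solved set $S\subseteq\Sym^d$ and every integer
$1\le m\le d/300$,
\[
\Prob\{W\in S,\ W\preceq LI\}\le\bigl(72\,e^{3600m}\rho\sqrt d\bigr)^m.
\]
\end{proposition}

\begin{proof}
Put $t_0:=2(300m)^2/d\le2d$. Then $g(t_0)=1200m$ and
$g'(t_0)=d/(300m)\ge1$. For $t_0\le t\le2d$ we have
$(L+t)g'(t)\le11d\,g'(t_0)$. For $t\ge2d$ we have $(L+t)g'(t)\le11d$. Since
$33/300\le1/8$, it follows that
\begin{equation}\label{eq:growth}
3m\,g'(t)\le\frac{D}{2(L+t)}\qquad(t\ge t_0).
\end{equation}
Also $g'(t)\ge1/(L+t)$ for all $t>0$, and hence
\begin{equation}\label{eq:absorb}
\frac{2d(L+t)}D=72\Bigl(1+\frac tL\Bigr)\le72\,e^{g(t)}.
\end{equation}

We show by downward induction on $j=m,\ldots,0$ that
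\begin{equation}\label{eq:induction}
J_j(S,t)\le(72\rho\sqrt d)^{m-j}\,e^{(3m-2j)g(t)}
\end{equation}
for all $\rho\in(0,1)$, all $\rho$-solved $S\subseteq\Sym^{d-j}$, and all
$t\ge t_0$. The case $j=m$ is \eqref{eq:trivial}.

Let $j<m$ and fix $S$. The function $J_j(S,t)e^{-(3m-2j)g(t)}$ is continuous on
$[t_0,\infty)$. It tends to zero at infinity by \eqref{eq:trivial}, because
$3m-2j>j$. It therefore attains its maximum, and it suffices to prove
\eqref{eq:induction} at a maximizer $t$. For $h>0$, maximality and
\eqref{eq:growth} give
\[
J_j(S,t+h)\le e^{3m[g(t+h)-g(t)]}J_j(S,t)
\le\Bigl(1+\frac h{L+t}\Bigr)^{D/2}J_j(S,t).
\]
Substituting into Lemma~\ref{lem:dilate} yields
\[
\Bigl[1-\Bigl(1+\frac h{L+t}\Bigr)^{-D/2}\Bigr]J_j(S,t)\le J_j^{<h}(S,t).
\]
For small $h$, bound the right side by Lemma~\ref{lem:deflate} and the
induction hypothesis. Divide by $h$ and let $h\downarrow0$, so that
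$\rho'\to\rho$. We obtain
\[
\frac D{2(L+t)}\,J_j(S,t)
\le d\,e^{g(t)}\rho\sqrt d\,(72\rho\sqrt d)^{m-j-1}e^{(3m-2j-2)g(t)}.
\]
Together with \eqref{eq:absorb}, this proves \eqref{eq:induction}.

The probability in the proposition is at most $J_0(S,t_0)$, and
$3mg(t_0)=3600m^2$.
\end{proof}

\section{A random quadratic that needs order \texorpdfstring{$d^2$}{d squared} measurements}
\label{sec:hardquad}

\begin{proof}[Proof of Theorem~\ref{thm:block}]
\emph{The distribution.} Set
\[
\eta:=\max\Bigl\{\frac{3d}{k-1},\frac1d\Bigr\}\le6d,
\qquad p:=\sqrt{d\eta}.
\]
Since $k-1\ge k/3$, we have $1\le p\le\min\{\sqrt6\,d,\ 3(1+d/\sqrt k)\}$.
Let $W$ be as in Proposition~\ref{prop:small}, and let $A=W+\eta I$. Define
\[
\mathcal G:=\{\norm W\le3d,\ \ e_1^\top A^{-1}e_1\le6\}.
\]
The matrix $W$ has the law of $\frac12X^\top X$, where $X$ is a
$(d+1)\times d$ standard Gaussian matrix \cite[Chapter~3]{muirhead}. The bound
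$\Prob\{\norm X>\sqrt{d+1}+\sqrt d+s\}\le e^{-s^2/2}$ from \cite{ds} gives
$\Prob\{\norm W>3d\}\le1/4$. Rotation invariance and
Lemma~\ref{lem:wishart}(iii) with $j=0$ give
\[
\E\,e_1^\top A^{-1}e_1\le\frac1d\sqrt{\frac{2d}\eta}\le\sqrt2.
\]
By Markov's inequality, $\Prob(\mathcal G)\ge1/2$.

Let $\nu_k$ be the law of $H=A/\eta$ given $\mathcal G$, and put
$b=e_1/\sqrt\eta$. On $\mathcal G$ we have $I\preceq H\preceq kI$,
$b^\top H^{-1}b\le6$, and $A\preceq LI$.

\emph{From objective error to a measured residual.} By conditioning on the
seed, we may assume that the algorithm is deterministic. Put
$\widehat x=\widehat y/\sqrt\eta$ and $r_0=e_1-A\widehat x$. Then
\[
q_H(\widehat y)-q_H^\star=\tfrac12r_0^\top A^{-1}r_0.
\]
Let $a=\lfloor d/10\rfloor$, so that $2a+1\ge d/6$. We use the classical
Chebyshev-type polynomial $P$ of degree $a$ defined by
\[
P(L\sin^2s)=\frac{\sin((2a+1)s)}{(2a+1)\sin s}.
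\]
It satisfies $P(0)=1$ and $\lambda P(\lambda)^2\le L/(2a+1)^2$ on $[0,L]$.
Write $P(\lambda)=1-\lambda P_1(\lambda)$ and set $x'=\widehat x+P_1(A)r_0$.
Then $e_1-Ax'=P(A)r_0$. On $\mathcal G$, an objective error of at most $\delta$
therefore implies
\[
\norm{e_1-Ax'}^2\le\frac{2\delta L}{(2a+1)^2}\le\rho^2,
\qquad \rho:=26\sqrt{\delta/d}<1.
\]

Consider the policy that measures $\tr A$, runs the algorithm, and then
measures all entries of $A\widehat x,Ar_0,\ldots,A^ar_0$ in this order. It is
defined on all of $\Sym^d$, and its depth is at most
\[
1+d^2/16+(a+1)d\le d^2/5.
\]
Both $x'$ and $e_1-Ax'$ are Borel functions of its transcript. For each
$\xi<\infty$, the set
\[
S_\xi:=\{A\in\Sym^d:\norm{x'}\le\xi,\ \norm{e_1-Ax'}\le\rho\}
\]
is thus $\rho$-solved.

\emph{Change of measure.} The density of $W+\eta I$ is at most
$e^{d\eta}=e^{p^2}$ times that of $W$. Choose $m=\lceil p/1500\rceil$. Then
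$m\le d/600+1\le d/300$, $m\le p$, and $p^2\le1500pm$. Apply
Proposition~\ref{prop:small} to $S_\xi$ and let $\xi\to\infty$. This gives
\[
\Prob\{q_H(\widehat y)-q_H^\star\le\delta\mid\mathcal G\}
\le2e^{p^2}\bigl(1872\,e^{3600m}\sqrt\delta\bigr)^m
\le\bigl(3744\,e^{5100p}\sqrt\delta\bigr)^m.
\]
For $\delta\le\delta_k$ we have $\delta^{1/4}\le e^{-8000p}$. The last
expression is then at most $\delta^{m/4}\le\delta^{1/4}$.
\end{proof}

\section{A smooth block with isotropic ends}\label{sec:smooth}

We now modify $q_H$ so that its Hessian is the identity both far from and very
near its minimizer. Fix a $C^\infty$ function $\chi:\R\to[0,1]$ equal to $1$ on
$(-\infty,1]$ and to $0$ on $[2,\infty)$.

\begin{lemma}[Transition between two Hessians]\label{lem:transition}
For each $k\ge1$ there are $\theta\in[(2k)^{-C},1)$ and
$\Phi\in C^\infty(\R^2)$, depending only on $k$, with the following property.
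Whenever $I\preceq H,H'\preceq kI$, the function
\[
G_{H,H'}(x):=\Phi(x^\top Hx,\,x^\top H'x)
\]
equals $\frac12x^\top Hx$ for $\norm x\ge1$, equals $\frac12x^\top H'x$ for
$\norm x\le\theta$, and satisfies
$\frac{15}{16}I\preceq\nabla^2G_{H,H'}\preceq\frac{17}{16}kI$ everywhere.
\end{lemma}

\begin{proof}
Let $\gamma:=[16(1+10\norm{\chi'}_\infty+8\norm{\chi''}_\infty)]^{-1}$. Define
$s_0=0$ and
\[
s_{i+1}=\min\bigl\{1,\ s_i+\gamma\max\{1/k,\min\{s_i,1-s_i\}\}\bigr\}.
\]
Each of the intervals $[0,1/k]$ and $[1-1/k,1]$ is crossed in $O(1/\gamma)$
steps. Between them, first $s_i$ grows and then $1-s_i$ shrinks geometrically.
Hence $s_N=1$ for some $N\le C\log(2k)$.

Put $H_i=(1-s_i)H+s_iH'$. We have $\pm(H'-H)\preceq kH_i$ and
$\pm\min\{s_i,1-s_i\}(H'-H)\preceq H_i$. Therefore
\begin{equation}\label{eq:step}
\pm(H_{i+1}-H_i)\preceq\gamma H_i.
\end{equation}
With $a_i(x)=\frac12x^\top H_ix$ and $v_i=4^{i+1}a_i$, define
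\[
G:=a_0+\sum_{i=0}^{N-1}\chi(v_i)\,(a_{i+1}-a_i).
\]
This is a fixed smooth function of $x^\top Hx$ and $x^\top H'x$. By
\eqref{eq:step}, $v_{i+1}\ge3v_i$. If $\norm x\ge1$, then every $v_i\ge2$ and
$G=a_0$. If $\norm x\le\theta:=2^{-N}k^{-1/2}$, then $v_i\le1$ for every $i<N$
and $G=a_N$.

It remains to bound the Hessian at a point $x$. If $v_i(x)<1$ for all $i<N$,
then $G=a_N$ near $x$. Otherwise let $i$ be the first index with $v_i(x)\ge1$.
Near $x$, the earlier cutoffs equal $1$ and the later ones vanish. In the
coordinates $w=2^{i+1}H_i^{1/2}x$, this gives
\[
4^{i+1}G=\tfrac12\norm w^2+\chi\bigl(\tfrac12\norm w^2\bigr)\,\tfrac12w^\top Ew,
\qquad E:=H_i^{-1/2}(H_{i+1}-H_i)H_i^{-1/2}.
\]
Here $\norm E\le\gamma$. The Hessian of the second term in $w$ is
\[
\chi E+\chi'(ww^\top E+Eww^\top)+\tfrac12(w^\top Ew)(\chi'I+\chi''ww^\top).
\]
It vanishes for $\norm w\ge2$, so its norm is at most $1/16$ by the choice of
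$\gamma$. Thus
$\frac{15}{16}H_i\preceq\nabla^2G(x)\preceq\frac{17}{16}H_i$.
\end{proof}

Fix $d\ge600$ and $k\ge3/2$. Take $b$, $\nu_k$, and $\delta_k$ from
Theorem~\ref{thm:block}. For $H$ in the set displayed there, put
\[
z_H:=H^{-1}b,\qquad r:=\sqrt{\delta_k/k}.
\]
Then $\norm{z_H}^2\le6$ and $\norm b^2\le6k$. Moreover,
\begin{equation}\label{eq:target}
\norm y<4\quad\text{and}\quad q_H(y)-q_H^\star\le\delta_k
\qquad\text{for all }y\in B(z_H,r).
\end{equation}

\begin{lemma}[One block]\label{lem:oneblock}
There are numbers $\bar r\ge8$ and $\zeta\in(0,r/32]$, independent of $H$, with
$2\zeta\bar r\le r$ and
\begin{equation}\label{eq:zeta}
\log(1/\zeta)\le C\bigl(\log(2k)+d/\sqrt k\bigr),
\end{equation}
and there are functions $\phi_H\in C^\infty(\R^d)$ such that
\begin{enumerate}[label=(\roman*)]
\item $\frac78I\preceq\nabla^2\phi_H\preceq\frac98kI$;
\item $\phi_H(y)=\frac12\norm y^2$ for $\norm y\ge\bar r$;
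\item $\phi_H(y)=q_H^\star+\frac12\norm{y-z_H}^2$ for
$\norm{y-z_H}\le2\zeta\bar r$;
\item $\phi_H(y)=\Lambda(y,q_H(y))$ for $y\notin B(z_H,r)$, where $\Lambda$ is
a continuous function that does not depend on $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
By scaling, the Hessian of $\chi(\norm y^2/\ell^2)\ip by$ has norm at most
$C\norm b/\ell$. Choose $\ell\in[4,C\sqrt k]$ so that this is at most $1/16$.
Put $\bar r=2\ell/\theta$ and
\[
\psi_H(y):=\bar r^2\,G_{I,H}(y/\bar r)-\chi(\norm y^2/\ell^2)\ip by.
\]
This function satisfies (i) and (ii), and it equals $q_H$ on $B(0,\ell)$. It
depends on $H$ only through $y^\top Hy=2q_H(y)+2\ip by$. Hence it has the form
$\Lambda(y,q_H(y))$.

Let $\phi_H=\psi_H$ outside $B(z_H,r)$. On this ball, set
\[
\phi_H(y):=q_H^\star+(r/2)^2\,G_{H,I}\bigl(2(y-z_H)/r\bigr).
\]
Both formulas equal $q_H$ on the annulus $r/2\le\norm{y-z_H}\le r$. So $\phi_H$
is smooth and satisfies (i), (ii), and (iv). Property (iii) holds with
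$2\zeta\bar r=\theta r/2$, that is, with $\zeta=\theta^2r/(8\ell)\le r/32$. The
bounds on $\theta$ and $\ell$ and the definition of $r$ give \eqref{eq:zeta}.
\end{proof}

\section{One objective contains all scales}\label{sec:nest}

Fix an integer $K\ge1$ and draw $H_1,\ldots,H_K$ independently from $\nu_k$.
Define centers and local coordinates by
\[
c_1=0,\qquad c_{i+1}=c_i+\zeta^{i-1}z_{H_i},\qquad
y_i(x)=\frac{x-c_i}{\zeta^{i-1}}.
\]
Then $y_i-z_{H_i}=\zeta y_{i+1}$. Starting from $F_0(x)=\frac12\norm x^2$, set
\[
F_i:=F_{i-1}+\zeta^{2i-2}\bigl[\phi_{H_i}(y_i)-\tfrac12\norm{y_i}^2\bigr],
\qquad F:=F_K.
\]
The \emph{target} of level $i$ is the ball
\[
\Omega_i:=\{x:\norm{y_i(x)-z_{H_i}}\le r\}=B(c_{i+1},\zeta^{i-1}r).
\]
Note that $F_i$, $\Omega_i$, and $y_{i+1}$ depend only on $H_1,\ldots,H_i$.

\begin{proposition}[Admissibility and locality]\label{prop:admissible}
The function $F$ is $C^\infty$ and satisfies
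$\frac78I\preceq\nabla^2F\preceq\frac98kI$. Its minimizer has norm at most $4$,
and $F-F^\star>56\zeta^{2K}$ outside $\Omega_K$. The targets are nested.
Outside $\Omega_i$,
\begin{equation}\label{eq:local}
F=F_i=F_{i-1}+\zeta^{2i-2}
\bigl[\Lambda(y_i,q_{H_i}(y_i))-\tfrac12\norm{y_i}^2\bigr].
\end{equation}
\end{proposition}

\begin{proof}
The inequality $2\zeta\bar r\le r$ and \eqref{eq:target} give
\begin{equation}\label{eq:nested}
\{\norm{y_{i+1}}\le2\bar r\}\subseteq\Omega_i\subseteq\{\norm{y_i}\le\bar r\}.
\end{equation}
Hence $\Omega_{i+1}\subseteq\Omega_i$. By Lemma~\ref{lem:oneblock}(ii),
$F_l=F_{l-1}$ wherever $\norm{y_l}\ge\bar r$. For $l>i$, this includes every
point outside $\Omega_i$. Lemma~\ref{lem:oneblock}(iv) now gives
\eqref{eq:local}.

We claim that $F_{i-1}-\frac12\zeta^{2i-2}\norm{y_i}^2$ is constant on
$\{\norm{y_i}\le2\bar r\}$ for $1\le i\le K+1$. This is clear for $i=1$. If it
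holds for some $i\le K$, then $F_i-\zeta^{2i-2}\phi_{H_i}(y_i)$ is constant on
the same ball. Lemma~\ref{lem:oneblock}(iii) and \eqref{eq:nested} then give
the claim for $i+1$.

It follows that $\nabla^2F_i=(\nabla^2\phi_{H_i})(y_i)$ on
$\{\norm{y_i}<2\bar r\}$, whereas $\nabla^2F_i=\nabla^2F_{i-1}$ on
$\{\norm{y_i}>\bar r\}$. The Hessian bounds follow by induction.

The claim for $i=K+1$ shows that the minimizer is $c_{K+1}$, which lies in
$\Omega_1\subseteq B(0,4)$. Outside $\Omega_K$, strong convexity and
$r\ge32\zeta$ give
$F-F^\star\ge\frac7{16}\zeta^{2K-2}r^2>56\zeta^{2K}$.
\end{proof}

\begin{proposition}[The costs of the levels add]\label{prop:sum}
Every randomized algorithm using $T\le Kd^2/40$ values of $F$ satisfies
\[
\Prob\{F(\widehat x)-F^\star\le56\zeta^{2K}\}\le1/5.
\]
\end{proposition}

\begin{proof}
Write $x_{T+1}=\widehat x$ and $T_0=\lfloor d^2/16\rfloor\ge d^2/20$. Let
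$\tau_0=1$. For $i\ge1$, let $\tau_i$ be the first $t\le T+1$ with
$x_t\in\Omega_i$, or $\infty$ if there is none. These times are nondecreasing.
Call level $i$ \emph{fast} if $\tau_i<\infty$ and $\tau_i-\tau_{i-1}<T_0$. This
includes the case $\tau_i=\tau_{i-1}<\infty$.

Condition on the seed and on $H_1,\ldots,H_{i-1}$. The matrix $H_i$ still has
law $\nu_k$. By \eqref{eq:local}, every answer before time $\tau_{i-1}$ is a
value of $F_{i-1}$. The conditioning therefore determines $\tau_{i-1}$ and all
answers before it. If $\tau_{i-1}=\infty$, then level $i$ is not fast.

Otherwise we build an algorithm for $q_{H_i}$. Continue the run from time
$\tau_{i-1}$ for $T_0$ points, or through $x_{T+1}$ if that comes first. At
each point $x_t$, evaluate $q_{H_i}(y_i(x_t))$ and answer with the right side
of \eqref{eq:local}. Finally, output the evaluated point $y_i(x_t)$ with the
smallest value of $q_{H_i}$. This uses at most $T_0$ linear measurements of
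$H_i$.

The simulated answers are correct outside $\Omega_i$. So if level $i$ is fast
in the true run, the simulated run reaches the same point
$x_{\tau_i}\in\Omega_i$. By \eqref{eq:target}, its output then has error at
most $\delta_k$. Theorem~\ref{thm:block} shows that level $i$ is fast with
probability at most $\delta_k^{1/4}\le1/10$.

By Markov's inequality, at least $K/2$ levels are fast with probability at most
$1/5$. If the output has error at most $56\zeta^{2K}$, then
$\widehat x\in\Omega_K$, and hence
\[
\sum_{i=1}^K(\tau_i-\tau_{i-1})\le T\le KT_0/2.
\]
This forces at least $K/2$ levels to be fast.
\end{proof}

\section{Calibration to the given parameters}\label{sec:calib}

Replacing $\kappa$ by a smaller $\kappa'$, with $\beta,R,\epsilon$ fixed,
shrinks the class and leaves $Q$ unchanged. We write $\mu'=\beta/\kappa'$.

\begin{proof}[Proof of Theorem~\ref{thm:quad}]
The upper bound is \eqref{eq:quad-upper}. For the lower bound, we restart a
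given algorithm until it reaches the accuracy of Theorem~\ref{thm:block}. Set
\[
k=\kappa':=\min\{\kappa,Q/800\}\ge2,\qquad
\vartheta:=\frac{8\epsilon}{\mu'R^2}=\frac{8k}Q\le\frac1{100}.
\]
Suppose that a $T$-call algorithm succeeds on the quadratics in
$\cF_{\mu,\beta}(d,R)$. Let $H\sim\nu_k$, $w_0=0$, and
$\Delta_i=3\vartheta^i$. Note that $q_H(w_0)-q_H^\star\le\Delta_0$. Given
$w_i$, run the algorithm with a fresh seed on
\[
f_i(x):=\mu's_i^{-2}\,q_H(w_i+s_ix),\qquad s_i:=\sqrt{8\Delta_i}/R,
\]
and set $w_{i+1}=w_i+s_i\widehat x$.

If $q_H(w_i)-q_H^\star\le\Delta_i$, then $\norm{w_i-z_H}\le\sqrt{2\Delta_i}$,
so $f_i\in\cF_{\mu,\beta}(d,R)$. With probability at least $2/3$, the new error
is then at most $s_i^2\epsilon/\mu'=\Delta_{i+1}$. Take
\[
n:=\Bigl\lceil\frac{\log(3/\delta_k)}{\log(1/\vartheta)}\Bigr\rceil.
\]
After $n$ runs, the error is at most $\Delta_n\le\delta_k$ with probability at
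least
\[
(2/3)^n>(3/100)^{n/4}\ge\Delta_n^{1/4}.
\]
Theorem~\ref{thm:block} therefore forces $nT>d^2/16$.

Since $\log(1/\vartheta)\ge\frac12\log(Q/k)\ge1$, we have
$n\le C[1+d/(\sqrt k\log(Q/k))]$. Hence
\[
T\ge c\,d\min\{d,\sqrt k\log(Q/k)\}.
\]
If $k=\kappa$, then
$\sqrt k\log(Q/k)\ge\frac12\sqrt\kappa[1+\log(Q/\kappa)]$. If $k=Q/800$, then
$\sqrt k\log(Q/k)\ge c\sqrt Q$. In both cases it is at least $cM_\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
If $M_\epsilon\le d$, Theorem~\ref{thm:quad} suffices. Suppose that
$M_\epsilon>d$. Then $Q>d^2$, and Theorem~\ref{thm:quad} gives $\Nr\ge cd^2$.
Set
\[
\kappa':=\min\{\kappa,d^2\},\qquad k:=\tfrac34\kappa'\ge\tfrac32,\qquad
K:=\Bigl\lfloor\frac{\log(Q/\kappa')}{2\log(1/\zeta)}\Bigr\rfloor.
\]
If $K\ge1$, take $F$ from Section~\ref{sec:nest} and define
\[
f(x):=\frac{\mu'R^2}{56}\,F\Bigl(\frac{8x}R\Bigr).
\]
Its Hessian lies between $\mu'I$ and $\frac97k\mu'I\preceq\beta I$, and its
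minimizer lies in $B(0,R/2)$. So $f\in\cF_{\mu,\beta}(d,R)$. Error $\epsilon$
for $f$ corresponds to error $56\kappa'/Q\le56\zeta^{2K}$ for $F$.
Proposition~\ref{prop:sum} thus gives $\Nr>Kd^2/40$.

For every $K\ge0$ we conclude that $\Nr\ge cd^2(1+K)$. By \eqref{eq:zeta},
\[
\Nr\ge c\,d^2\Bigl[1+\frac{\log(Q/\kappa')}{\log d+d/\sqrt{\kappa'}}\Bigr].
\]
If $d/\sqrt{\kappa'}>\log d$, then $\kappa'=\kappa<d^2$, and the bracket is at
least
\[
\frac{\sqrt\kappa}{2d}[1+\log(Q/\kappa)]\ge\frac{M_\epsilon}{2d}.
\]
Otherwise, using $\kappa'\le d^2<Q$, the bracket is at least
\[
1+\frac{\log Q-2\log d}{2\log d}=\frac{\log Q}{2\log d}
\ge\frac13\Bigl(1+\frac{\log Q}{\log d}\Bigr).
\]
This proves the bound. Every objective used in the proof is $C^\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:opt}]
If $\sqrt\kappa\le d/\log d$, then
$M_\epsilon\le d(1+\log Q)/\log d\le d(1+\log Q/\log d)$. Under either
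hypothesis, Theorem~\ref{thm:lower} therefore gives $cdM_\epsilon$, which
matches Theorem~\ref{thm:upper}. The last assertion follows from
$d\log Q\le(\log d)\cdot d(1+\log Q/\log d)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lip}]
Take $R=1$, $\beta=1/2$, and $\kappa=Q=1/(2\epsilon)\ge d^2$. Every function in
the class is $1$-Lipschitz on $B(0,1)$ and has its minimizer there. Since
$\sqrt s/\log s$ increases for $s\ge e^2$, we have
$M_\epsilon=\sqrt Q\ge d\log Q/(2\log d)$. Now apply Theorem~\ref{thm:lower}.
\end{proof}

\section{The resulting complexity landscape}\label{sec:land}

Under \eqref{eq:assume}, the results divide the parameters as follows.

\begin{center}\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}llll@{}}
\toprule
Region & Lower bound & Upper bound & Status\\
\midrule
$\kappa\le(d/\log d)^2$ & $\Omega(dM_\epsilon)$ & $O(dM_\epsilon)$ & Optimal\\
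$M_\epsilon\le d$ & $\Omega(dM_\epsilon)$ & $O(dM_\epsilon)$ & Optimal\\
All other parameters & Theorem~\ref{thm:lower} & Theorem~\ref{thm:upper}
 & Within $O(\log d)$\\
Quadratics, all parameters & $\Omega(d\min\{M_\epsilon,d\})$
 & $O(d\min\{M_\epsilon,d\})$ & Optimal\\
\bottomrule
\end{tabular}
\end{center}

\subsection{The condition-number threshold}
The threshold $(d/\log d)^2$ is where the two terms of \eqref{eq:zeta} balance.
Below it, the hard quadratics occupy a constant fraction of the logarithmic
range of radii. Above it, the transitions between Hessians dominate, and our
proof charges the algorithm nothing for crossing them.

\subsection{What remains open}
\begin{enumerate}[label=(\roman*)]
\item For $\kappa\ge d^2$ and $Q\to\infty$, the number of values per digit of
accuracy lies between $cd^2/\log d$ and $Cd^2$. We do not know its exact order.
\item The hard functions are infinitely differentiable, but their third
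derivatives are not bounded uniformly in $K$. The lower bounds beyond $d^2$ do
not apply to classes with a prescribed Lipschitz constant for the Hessian.
\end{enumerate}

\section{Conclusion}
For $2\le\kappa\le(d/\log d)^2$, acceleration with finite differences uses the
optimal number of exact values at every accuracy, up to a universal constant.
Randomization and queries outside the ball do not change the order. For larger
condition numbers, the better of acceleration and the center-of-gravity method
is optimal up to $O(\log d)$.

\appendix
\section{Auxiliary Wishart facts}\label{app:wishart}

We use two classical formulas \cite[Chapters~2 and~3]{muirhead}. The first is
integration in spectral coordinates. For a constant $c_n>0$ and a
Haar-distributed orthogonal matrix $O$,
\begin{equation}\label{eq:weyl}
\int_{\Sym^n}\varphi(A)\,dA=c_n\int_{\lambda_1<\dots<\lambda_n}
\E_O\,\varphi\bigl(O\operatorname{diag}(\lambda)O^\top\bigr)
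\prod_{i<l}(\lambda_l-\lambda_i)\,d\lambda.
\end{equation}
The second is the multivariate gamma integral
\begin{equation}\label{eq:gamma}
Z(n,j):=\int_{\{A\in\Sym^n:A\succeq0\}}(\det A)^je^{-\tr A}\,dA
=\pi^{n(n-1)/4}\prod_{i=2}^{n+1}\Gamma\Bigl(j+\frac i2\Bigr).
\end{equation}
In this notation, $Z_j=Z(d-j,j)$.

\begin{proof}[Proof of Lemma~\ref{lem:wishart}]
(i) In \eqref{eq:weyl}, put $\sigma=\lambda_1$ and
$\lambda_i'=\lambda_{i+1}-\sigma$. The product of differences becomes
$\prod_i\lambda_i'\prod_{i<l}(\lambda_l'-\lambda_i')$. A Haar matrix can be
written as $(u,V_uO')$, with $u$ uniform and $O'$ an independent Haar matrix of
order $n-1$. Applying \eqref{eq:weyl} in dimension $n-1$ proves (i) with
$\omega_n=c_n/c_{n-1}$.

(ii) Taking $\varphi(A)=e^{-\tr A}$ in (i) gives
$\omega_n=nZ(n,0)/Z(n-1,1)$. By \eqref{eq:gamma},
\[
\frac{Z(n-1,j+1)}{Z(n,j)}
=\pi^{-(n-1)/2}\frac{\Gamma(j+1+n/2)}{\Gamma(j+1)\Gamma(j+3/2)}.
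\]
Dividing by the same identity at $j=0$, with $n$ fixed, yields
\[
\frac{\omega_nZ_{j+1}}{Z_j}
=n\prod_{i=1}^j\frac{n/2+i}{i(i+1/2)}
=\frac{\prod_{i=0}^j(2n+4i)}{2\,(2j+1)!}
\le\frac{d\,(2d)^j}{(2j+1)!}.
\]
The last step uses that the $j+1$ factors in the numerator have arithmetic mean
$2n+2j=2d$. For $t\le2d$, we have
$(2dt)^j/(2j+1)!\le e^{\sqrt{2dt}}\le e^{g(t)}$. The bound by $e^{g(t)}$
persists for $t\ge2d$, because there $j/t\le g'(t)$.

(iii) By \eqref{eq:weyl}, the eigenvalues have density proportional to
\[
\prod_{i<l}(\lambda_l-\lambda_i)\prod_i(\lambda_i+t)^je^{-\lambda_i}
\qquad\text{on }0<\lambda_1<\dots<\lambda_n.
\]
Let $w(\lambda)=\lambda/(\lambda+t)$. Multiply the density by the vector field
$(w(\lambda_i))_{i\le n}$ and integrate the divergence. There are no boundary
terms: $w(0)=0$, the density vanishes when two eigenvalues meet, and it decays
exponentially. Thus
\[
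0=\E\Bigl[\sum_i\frac t{(\lambda_i+t)^2}
+\sum_{i<l}\frac t{(\lambda_i+t)(\lambda_l+t)}
+\sum_iw(\lambda_i)\Bigl(\frac j{\lambda_i+t}-1\Bigr)\Bigr].
\]
The first two sums total at least $\frac t2[\tr(A+tI)^{-1}]^2$, and the third
is at least $-n$. Hence $\E\tr(A+tI)^{-1}\le\sqrt{2n/t}$.

Since also $\tr(A+tI)^{-1}\le n/t$, this expectation is at most $g'(t)$. The
logarithmic derivative in $t$ of the integral in (iii) is
$j\,\E\tr(A+tI)^{-1}\le jg'(t)$. Integrating from $0$ proves the second
assertion.

(iv) For $n\ge3$, the density of $\ip uv$ is largest at $0$, where it equals
$\Gamma(n/2)/[\sqrt\pi\,\Gamma((n-1)/2)]\le\sqrt{n/(2\pi)}$. Multiplying by
$2\rho$ gives the claim.
\end{proof}

\end{document}
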